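# A maximal decidable structure from an irrational rotation

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1966 Elgot and Rabin asked whether there is a structure with a decidable first-order theory whose every expansion by a non-definable relation has an undecidable theory. We show that there is. Our examples live on $\mathbb Z$ and have a finite language. They are obtained by pulling back the order of the circle along an orbit of the golden rotation and forgetting the origin. The theories of all their proper expansions can be made non-computable relative to any prescribed oracle. We also give an example that is a computable structure.

## 1. Introduction

Throughout, *definable* means first-order definable without parameters, and interpretations are also without parameters. A structure $\mathcal M$ is **maximal decidable** if $\mathrm{Th}(\mathcal M)$ is decidable and $\mathrm{Th}(\mathcal M,R)$ is undecidable for every relation $R$, of any arity, that is not definable in $\mathcal M$. Elgot and Rabin [6] asked whether such a structure exists. See [4] for this formulation and its history.

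### Previous results

To my knowledge the question has remained open. The strongest positive result is due to Bès and Cégielski [2]. They constructed a structure with a decidable theory whose every expansion *by a constant* has an undecidable theory.

The other results exclude classes of examples.

- Soprunov [13] showed that no expansion of $(\mathbb N,<)$ is maximal decidable. Earlier he had used forcing to show that no countable structure is maximal for weak monadic logic [12]. See also Remark 5.5.
- Bès and Cégielski [3] gave a condition on the Gaifman graph that implies non-maximality.
- Bès and Rabinovich [4, 5] showed that no infinite countable labelled chain is maximal for monadic second-order logic.

### New results

Let $\theta=(3-\sqrt5)/2$, and write $\{x\}$ for the fractional part of $x$. For $\rho\in(0,1)$ define
$$s\prec_\rho t\iff\{s\theta+\rho\}<\{t\theta+\rho\},\qquad 
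\mathcal M_\rho=(\mathbb Z;\ <,\ x+y=z+w,\ \prec_\rho).$$

**Theorem 1.** There is a complete decidable theory $T$ with the following property. For every $A\subseteq\mathbb N$ there are continuum many pairwise non-isomorphic models $\mathcal M_\rho$ of $T$ such that, for all $r\ge1$ and all $R\subseteq\mathbb Z^r$,
$$\mathrm{Th}(\mathcal M_\rho,R)\le_T A\quad\Longrightarrow\quad R\text{ is definable in }\mathcal M_\rho .$$
In particular, maximal decidable structures exist.

Taking $A$ to be true arithmetic gives a structure with a decidable theory none of whose proper expansions has an arithmetical theory. The theorem also answers the weaker version of the question in which definitions may use parameters. The order $\prec_\rho$ can be replaced by a single unary Sturmian predicate (Remark 6.4).

**Theorem 2.** There is a maximal decidable structure, in a finite relational language, whose universe and basic relations are computable.

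### Method

The cyclic order underlying $\mathcal M_\rho$ comes from Tran and Walsberg [14]. They obtain continuum many tame expansions of $(\mathbb Z,+)$ by pulling back the cyclic order of $\mathbb R/\mathbb Z$ along irrational characters, and they control these expansions with Kronecker's theorem. They also observe that all cuts of such an order can be added without losing tameness.

We fix the character and use the *cut* as the continuous parameter. The order $\prec_\rho$ is their cyclic order $C_\theta$, cut open at $-\rho$. Since the origin is not named, $\mathcal M_\rho$ sees only the orbit $\rho+\mathbb Z\theta$, which amounts to the tail of the Ostrowski expansion of $\rho$. Hiding information by leaving all points unnamed is also the idea behind [2].

We place in this tail information that the theory cannot read (§3), but that every non-periodic set of digit positions can read (§4). We then prove that every proper expansion defines such a set (§5). These steps are carried out in digit coordinates. Section 6 translates them to $\mathcal M_\rho$, and §7 proves Theorem 2.

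## 2. Preliminaries

We identify $X\subseteq\mathbb N$ with its characteristic word $X(0)X(1)\cdots$. We write $X=^*Y$ if the symmetric difference $X\triangle Y$ is finite. A *gap* of $X$ is a pair $c<c'$ of consecutive elements of $X$, and its *length* is $c'-c$. We abbreviate "ultimately periodic" to u.p.

Let $\mathrm{Fin}$ be the set of finite subsets of $\mathbb N$. For $C\subseteq\mathbb N$ put $S_C=\{X:X=^*C\}$, and consider the many-sorted structures
$$\mathcal W=(\mathbb N,\mathrm{Fin};<,\in),\qquad \mathcal W_C=(\mathbb N,\mathrm{Fin},S_C;<,\in).$$
The set $C$ is not named in $\mathcal W_C$.

The structure $\mathcal W$ defines each natural number and each u.p. set. It can quantify over finite sequences from a fixed finite set, so it can express the existence of runs of finite automata.

We use three classical facts.

**Fact A** (Büchi [1]). From a monadic second-order formula $\varphi(Z)$ over $(\mathbb N,<)$ one can compute a morphism $h$ from $\{0,1\}^*$ to a finite monoid with the following property. If $u_i,u_i'$ are nonempty words with $h(u_i)=h(u_i')$ for all $i$, then $u_0u_1\cdots$ satisfies $\varphi$ if and only if $u_0'u_1'\cdots$ does. Moreover, given $\varphi,u,w$, it is decidable whether $uw^\omega$ satisfies $\varphi$.

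Let $q_0=1$, $q_1=2$ and $q_{i+2}=q_{i+1}+q_i$. Let $\Omega$ be the set of subsets of $\mathbb N$ containing no two consecutive integers.

**Fact B** (Zeckendorf's theorem; Frougny [7], see also [9]). The map $F\mapsto[F]:=\sum_{i\in F}q_i$ is a bijection $\Omega\cap\mathrm{Fin}\to\mathbb N$. Subsets of $[0,k)$ correspond to the numbers below $q_k$. For $F\ne G$ we have $[F]<[G]$ if and only if $\max(F\triangle G)\in G$. The relation $[F]+[G]=[H]$ is recognised by a finite automaton, hence is definable in $\mathcal W$.

**Fact C** (Kronecker). Every orbit of an irrational rotation is dense in $\mathbb R/\mathbb Z$.

Finally, in a monoid with at most $m$ elements,
$$x^d=x^{d'}\quad\text{whenever } d,d'\ge m\text{ and }d\equiv d'\pmod{m!}.\tag{1}$$

## 3. Continuum many tails with one decidable theory

For $n\ge1$ put
$$N_n=(n+2)!,\qquad \ell(n)=\max\{k\ge1: k!\mid n\},\qquad a_n=N_{\ell(n)}+2 .$$
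Each $k\ge1$ equals $\ell(n)$ for infinitely many $n$.

**Definition.** A set $C\subseteq\mathbb N$ is **admissible** if there are $0=b_1<b_2<\cdots$ such that, for each $n\ge1$, the set $C\cap[b_n,b_{n+1})$ consists of points
$$b_n<b_n+a_n<c_{n,1}<c'_{n,1}<\dots<c_{n,N_n}<c'_{n,N_n}$$
satisfying these conditions:

1. $b_n\equiv0\pmod{N_n}$;
2. $c_{n,i}\equiv c'_{n,i}\equiv a_n+i\pmod{N_n}$ for $1\le i\le N_n$;
3. every gap of $C$ between $b_n+a_n$ and $b_{n+1}$ has length at least $N_n$.

We call $[b_n,b_{n+1})$ the $n$th *block*, $\ell(n)$ its *label*, and the pairs $(c_{n,i},c'_{n,i})$ its *test pairs*. Each block has one test pair in every residue class modulo $N_n$. When an admissible set is built from left to right, each of $c_{n,i}$, $c'_{n,i}$ and $b_{n+1}$ may be any sufficiently large member of a prescribed residue class.

Modulo $N_n$, the successive gap lengths from $b_n$ to $b_{n+1}$ are
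$$a_n,\ 1,0,\ 1,0,\ \dots,\ 1,0,\ -a_n .\tag{2}$$
Reducing modulo 3 shows that the gaps of length $\equiv2$ are exactly the first gaps of the blocks. The gaps of length $\equiv 0$ are exactly the test pairs.

Let $w_n$ be the subword of $C$ on its $n$th block, and write $\langle d\rangle$ for the word $10^{d-1}$.

**Lemma 3.1.** Let $h$ be a morphism from $\{0,1\}^*$ to a monoid with at most $m$ elements, where $m\ge2$. Put $N=N_m$, $j(n)=\min(\ell(n),m)$, and
$$z_j=\langle N_j+2\rangle\,\big(\langle N+1\rangle\langle N\rangle\big)^N\,\langle 3N-N_j-2\rangle\qquad(1\le j\le m).$$
Then $h(w_n)=h(z_{j(n)})$ for every admissible $C$ and every $n\ge m$. Moreover, $j(n)$ depends only on $n$ modulo $m!$.

*Proof.* By (1), $h(\langle d\rangle)=h(\langle d'\rangle)$ if $d,d'\ge N$ and $d\equiv d'\pmod N$. The numbers $a_n$ and $N_{j(n)}+2$ are either equal, or both at least $N$ and congruent modulo $N$. Since $N\mid N_n$, condition 3 and (2) let us replace the other gap lengths by $N+1$, $N$ and $3N-N_{j(n)}-2$, as appropriate. By (1), the exponent $N_n$ may then be replaced by $N$. The last assertion follows from the definition of $\ell$. ∎

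**Proposition 3.2.** All structures $\mathcal W_C$ with $C$ admissible have the same theory, and this theory is decidable.

*Proof.* Finiteness and $=^*$ are expressible in monadic second-order logic over $(\mathbb N,<)$. So from a sentence $\sigma$ we can compute a monadic formula $\varphi(Z)$ expressing $\mathcal W_Z\models\sigma$. Its truth value is unchanged by finite modifications of $Z$.

Compute $h$ as in Fact A, and then $m$, $N$ and the words $z_j$ as in Lemma 3.1. Let $C$ be admissible. Then $C$ satisfies $\varphi$ if and only if $0^{b_m}w_mw_{m+1}\cdots$ does. As $b_m$ is a positive multiple of $N$, we have $h(0^{b_m})=h(0^N)$. Hence $\mathcal W_C\models\sigma$ if and only if
$$0^N\big(z_{j(m)}z_{j(m+1)}\cdots z_{j(m+m!-1)}\big)^\omega$$
satisfies $\varphi$. This condition is decidable and does not involve $C$. ∎

## 4. Every non-periodic set reads the hidden information

A set $B\subseteq\mathbb N$ *splits* a pair if it contains exactly one of its two members. For $k\ge1$, let $\sigma_k$ be the following sentence about $(\mathcal W_C,B)$:

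> Some $X\in S_C$ has gaps $(c,c')$, with $c$ arbitrarily large, such that $3\mid c'-c$, the set $B$ splits $(c,c')$, and the last earlier gap of $X$ of length $\equiv2\pmod 3$ has length $N_k+2$.

For admissible $C$, this sentence holds if and only if $B$ splits infinitely many test pairs in blocks with label $k$.

**Proposition 4.1.** For each $A\subseteq\mathbb N$ there are continuum many admissible $C$ such that
$$\mathrm{Th}(\mathcal W_C,B)\not\le_T A\quad\text{for every }B\subseteq\mathbb N\text{ that is not u.p.}\tag{$D_A$}$$

*Proof.* Each natural number is definable, uniformly, so $B\le_T\mathrm{Th}(\mathcal W_C,B)$. Thus only sets $B\le_TA$ need attention. List as $(B_k,T_k)_{k\ge1}$ all pairs consisting of an $A$-computable set that is not u.p. and an $A$-computable set of sentences.

Build $C$ block by block. Consider block $n$, and let $k=\ell(n)$.

- If $\sigma_k\in T_k$, choose all its test pairs so that $B_k$ does not split them. This is possible because every residue class has infinitely many members in $B_k$ or infinitely many outside $B_k$.
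- If $\sigma_k\notin T_k$, choose at least one test pair that $B_k$ splits. This is possible because $B_k$ is not u.p., so some residue class modulo $N_n$ has infinitely many members both inside and outside $B_k$.

Then $(\mathcal W_C,B_k)\models\sigma_k$ if and only if $\sigma_k\notin T_k$. So $\mathrm{Th}(\mathcal W_C,B_k)\ne T_k$ for every $k$, which proves $(D_A)$. There are infinitely many choices for each $b_{n+1}$, so we obtain continuum many sets $C$. ∎

## 5. Every proper expansion defines a non-periodic set

Call an expansion $\mathcal N$ of $\mathcal W_C$ **periodic** if every subset of $\mathbb N$ definable in $\mathcal N$ is u.p. We show that, for admissible $C$, a periodic expansion defines nothing new.

The first lemma treats the sorts $\mathbb N$ and $\mathrm{Fin}$. It is an analogue of the Michaux–Villemaire theorem for Presburger arithmetic [11]. The proof uses the length-by-length Myhill–Nerode equivalence, as in [10].

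**Lemma 5.1.** Let $\mathcal N$ be periodic.

(a) If $f:\mathbb N\to\mathbb N$ is definable in $\mathcal N$, then $f(n)-n$ is bounded above.

(b) If $L\subseteq\mathrm{Fin}^r$ is definable in $\mathcal N$, then $L$ is definable in $\mathcal W$.

*Proof.* (a) Put $g(n)=1+\max(n,f(0),\dots,f(n))$ and $O=\{0,g(0),g(g(0)),\dots\}$. The set $O$ is definable: $n\in O$ if and only if $n$ lies in a finite set $F$ with $F\subseteq\{0\}\cup g(F)$. Being infinite and u.p., $O$ has all gap lengths bounded by some $b$. Given $n$, let $o$ be the least element of $O$ with $o\ge n$. Then $f(n)\le g(o)\le n+2b$.

(b) Regard tuples in $\mathrm{Fin}^r$ as eventually zero infinite words over $\Sigma=\{0,1\}^r$. For $u,u'\in\Sigma^n$, write $u\sim_nu'$ if
$$uz0^\omega\in L\iff u'z0^\omega\in L\qquad\text{for all }z\in\Sigma^*.$$
Let $f(n)$ be the least $m\ge n$ such that any two inequivalent words of length $n$ are distinguished by some $z$ occupying the positions $[n,m)$. This function is definable in $\mathcal N$, so $f(n)\le n+c$ for some constant $c$. Hence $\sim_n$ has at most $2^{|\Sigma|^c}$ classes.

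Number the classes of $\sim_n$ in the lexicographic order of their least members. Let $\tau_n$ be the table that records:

- for each class number and each letter $a$, the number of the $\sim_{n+1}$-class obtained by appending $a$;
- which classes consist of words $u$ with $u0^\omega\in L$.

There are finitely many possible tables. For each table $\tau$, the set $\{n:\tau_n=\tau\}$ is definable in $\mathcal N$. Therefore $(\tau_n)$ is u.p. A finite automaton can thus keep track of the current table and class number, and so recognise $\{u:u0^\omega\in L\}$. Hence $L$ is definable in $\mathcal W$. ∎

The next lemma concerns an automaton reading $C$ backwards from infinity. It says that the state is eventually constant on a set of positions that can be recognised from the tail of $C$.

**Lemma 5.2.** Let $C$ be admissible and $Q$ a finite set. Let $(\delta_i)_{i\in\mathbb N}$ be a u.p. sequence of maps $Q\times\{0,1\}\to Q$. Suppose that $\lambda_i\in Q$ satisfy
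$$\lambda_i=\delta_i(\lambda_{i+1},C(i))\qquad\text{for all }i.$$
Then there are $k\ge1$ and $\mu\in Q$ such that $\lambda_{b_n}=\mu$ for all sufficiently large multiples $n$ of $k!$.

*Proof.* Choose $p\ge 1$ and maps $\delta'_t$, for $t\in\mathbb Z/p$, such that $\delta_i=\delta'_{i\bmod p}$ for large $i$. Define a morphism $h$ from $\{0,1\}^*$ to the monoid of self-maps of $Q\times\mathbb Z/p$ by
$$h(a)(j,t)=(\delta'_{t-1}(j,a),\,t-1),\qquad h(uu')=h(u)\circ h(u').$$
Put $y_n=(\lambda_{b_n},\,b_n\bmod p)$. Then $y_n=h(w_n)(y_{n+1})$ for large $n$.

Let $m\ge2$ bound the size of the monoid. By Lemma 3.1, the element $x=h(w_n\cdots w_{n+m!-1})$ is the same for all positive multiples $n$ of $m!$. By (1), $e=x^{m!}$ is idempotent.

Put $k=2m$, so that $(m!)^2\mid k!$. For positive multiples $n$ of $k!$ we have $h(w_n\cdots w_{n+k!-1})=x^{k!/m!}=e$. Hence, for large such $n$,
$$y_n=e(y_{n+k!})=e(e(y_{n+2\cdot k!}))=e(y_{n+2\cdot k!})=y_{n+k!}.\qquad∎$$

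**Proposition 5.3.** Let $C$ be admissible, and let $\mathcal N$ be a periodic expansion of $\mathcal W_C$. Then every relation definable in $\mathcal N$ is definable in $\mathcal W_C$.

*Proof.* Write $S=S_C$. Numbers can be coded by singletons, and $(X,Y)\mapsto X\triangle Y$ is a definable surjection $S^2\to\mathrm{Fin}$. So it suffices to treat an $\mathcal N$-definable relation $R\subseteq S^r$.

For $X\in S$ and $F\subseteq[0,n)$, put $F*_nX=F\cup(X\cap[n,\infty))$. Define the *$n$-pattern* of $X$ to be
$$R_n(X)=\{(F_1,\dots,F_r):\ F_i\subseteq[0,n),\ (F_1*_nX,\dots,F_r*_nX)\in R\}.$$
It depends only on $X\cap[n,\infty)$. The relation $\bar F\in R_n(X)$ is definable in $\mathcal N$, in the variables $\bar F,n,X$.

*Step 1: the number of $n$-patterns is bounded independently of $n$.* Let $f(n)$ be the least $m\ge n$ such that
$$\exists X\in S\ \ \forall Y\in S\ \ \exists F\subseteq[0,m)\quad R_n(F*_mX)=R_n(Y).$$
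Such an $m$ exists, because there are finitely many $n$-patterns and any finitely many members of $S$ agree from some point on.

The function $f$ is definable in $\mathcal N$, so $f(n)\le n+c$ for a constant $c$, by Lemma 5.1(a). For fixed $X$, the pattern $R_n(F*_mX)$ depends only on $F\cap[n,m)$. Hence there are at most $2^c$ different $n$-patterns. Put $Q=\{1,\dots,2^c\}$.

*Step 2: the list of patterns is definable in $\mathcal W$.* Order the tuples $\bar F$ lexicographically. Order the $n$-patterns by comparing them at the first tuple on which they differ. Let $\lambda_n(X)\in Q$ be the rank of $R_n(X)$ among the $n$-patterns of members of $S$.

Since $Q$ is finite, each relation $\lambda_n(X)=j$ is definable in $\mathcal N$. So is
$$L_j=\{(n,\bar F):\ \exists X\in S\ (\lambda_n(X)=j\ \wedge\ \bar F\in R_n(X))\}.$$
By Lemma 5.1(b), each $L_j$ is definable in $\mathcal W$.

*Step 3: the ranks obey a periodic recursion.* For $F_1,\dots,F_r\subseteq[0,n)$ we have
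$$\bar F\in R_n(X)\iff\big(F_i\cup(X\cap\{n\})\big)_{i\le r}\in R_{n+1}(X).$$
So $R_{n+1}(X)$ and $X(n)$ determine $R_n(X)$. Hence there are maps $\delta_n:Q\times\{0,1\}\to Q$ such that
$$\lambda_n(X)=\delta_n(\lambda_{n+1}(X),X(n))\qquad\text{for all }X\in S.\tag{3}$$
We give $\delta_n$ the value $1$ at arguments that do not occur in (3). Each set $\{n:\delta_n(j,a)=j'\}$ is then definable in $\mathcal N$. So the sequence $(\delta_n)$ is u.p.

*Step 4: the ranks are definable in $\mathcal W_C$.* Apply Lemma 5.2 to the sequence $\lambda_i(C)$, obtaining $k$ and $\mu$. For $X\in S$, let $H(X)$ be the set of left endpoints of those gaps of $X$ whose length is $\equiv2\pmod3$ and at least $N_k+2$. The relation $i\in H(X)$ is definable in $\mathcal W_C$, and
$$H(X)=^*\{b_n:k!\mid n\}.$$
Also $\lambda_i(X)=\lambda_i(C)$ for large $i$, since $X=^*C$. Thus $\lambda_i(X)=\mu$ for all large $i\in H(X)$.

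By (3), the condition $\lambda_n(X)=j$ is therefore equivalent to the following:

> For all sufficiently large $i\in H(X)$ there is a sequence $j_n,\dots,j_i$ in $Q$ with $j_n=j$, $j_i=\mu$, and $j_t=\delta_t(j_{t+1},X(t))$ for $n\le t<i$.

Since $(\delta_t)$ is u.p., this is expressible in $\mathcal W_C$ without parameters.

*Step 5: conclusion.* A tuple $(X_1,\dots,X_r)$ lies in $R$ if and only if there is $n$ such that the $X_i$ agree on $[n,\infty)$ and
$$\bigvee_{j\in Q}\Big(\lambda_n(X_1)=j\ \wedge\ \big(n,X_1\cap[0,n),\dots,X_r\cap[0,n)\big)\in L_j\Big).$$
By Steps 2 and 4, this defines $R$ in $\mathcal W_C$. ∎

**Corollary 5.4.** Let $C$ be admissible and satisfy $(D_A)$. Then $\mathrm{Th}(\mathcal W_C)$ is decidable, and every relation $R$ with $\mathrm{Th}(\mathcal W_C,R)\le_TA$ is definable in $\mathcal W_C$.

*Proof.* Decidability is Proposition 3.2. If $B\subseteq\mathbb N$ is definable in $(\mathcal W_C,R)$, then
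$$\mathrm{Th}(\mathcal W_C,B)\le_T\mathrm{Th}(\mathcal W_C,R)\le_TA,$$
so $B$ is u.p. by $(D_A)$. Thus $(\mathcal W_C,R)$ is periodic, and Proposition 5.3 applies. ∎

We may regard $\mathcal W_C$ as a one-sorted structure with a unary predicate for each sort. Every relation on it is a finite union of sorted relations, so the corollary still holds. This already answers the question of Elgot and Rabin.

**Remark 5.5.** In [4], a theorem of Soprunov [12] is reported in this form: a structure that interprets a regular ordering is not maximal. A partial order is *regular* if below every element there are two incompatible elements.

Our structures interpret the full binary tree. So that statement cannot hold in this generality when decidability refers to the parameter-free theory. I have not been able to consult the original of [12] and make no claim about its hypotheses.

The obstruction to forcing is concrete. A generic branch $B$ of the tree is not u.p., so under $(D_A)$ the theory of $(\mathcal W_C,B)$ is undecidable. A generic branch must meet the dense sets definable *with parameters*, and decidability of $\mathrm{Th}(\mathcal W_C)$ gives no effective access to these sets. Our examples do not conflict with the result on weak monadic logic or with [13].

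## 6. The rotation

We now show that $\mathcal W_C$ is $\mathcal M_\rho$ written in digit coordinates. The coordinates are Ostrowski's. Their use to pass between rotations and monadic logic follows Hieronymi [8]. We give the details because our definitions must not use an origin.

Put $\alpha=(\sqrt5-1)/2$, so that $\theta=\alpha^2=1-\alpha$. Let $\beta_i=\theta(-\alpha)^i$. Then $\beta_0=\theta$, $\beta_1=2\theta-1$ and $\beta_{i+2}=\beta_{i+1}+\beta_i$. Hence
$$\beta_i\equiv q_i\theta\pmod 1 .$$
For $X\in\Omega$ put $v(X)=\sum_{i\in X}\beta_i$. Then $-\theta\le v(X)\le1-\theta$. The lower bound is attained only by the set of odd numbers, and the upper bound only by the set of even numbers. Call $X$ *exceptional* if it contains all large numbers of one parity.

**Lemma 6.1.** Let $X,Y\in\Omega$ be distinct, and suppose that $i=\min(X\triangle Y)$ lies in $X$. Then $(-1)^i(v(X)-v(Y))\ge0$. The inequality is strict unless both sets are exceptional.

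*Proof.* Put $X'=\{t\in\mathbb N:t+i+2\in X\}$ and $Y'=\{t\in\mathbb N:t+i+1\in Y\}$. Then
$$v(X)-v(Y)=(-\alpha)^i\big(\theta+\alpha^2v(X')+\alpha v(Y')\big).$$
The last factor is at least $\theta(1-\alpha^2-\alpha)=0$. Equality requires that $X'$ and $Y'$ both be the set of odd numbers. ∎

Fix an admissible $C$. All its gaps have length at least 6, so $C$ lies in $\Omega$ and is not exceptional. Put
$$\rho=\rho(C)=v(C)+\theta\in(0,1).$$
For $X\in S_C\cap\Omega$ let $\nu(X)=\sum_{i\in X\setminus C}q_i-\sum_{i\in C\setminus X}q_i$. Then
$$v(X)+\theta=\{\nu(X)\theta+\rho\}.\tag{4}$$
By Lemma 6.1, $\nu$ is injective.

The map $\nu$ is also onto $\mathbb Z$. Given $s$, choose $c\in C$ with $q_c\ge|s|$. Then $0\le[C\cap[0,c]]+s<q_{c+2}$, so this number equals $[F]$ for some $F\in\Omega$ with $F\subseteq[0,c+1]$. The set $F\cup(C\cap(c,\infty))$ lies in $S_C\cap\Omega$ and has $\nu$-value $s$.

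Write $X_s=\nu^{-1}(s)$.

**Lemma 6.2.** Under $s\mapsto X_s$, the relations of $\mathcal M_\rho$ are definable in $\mathcal W_C$ by formulas independent of $C$.

*Proof.* For all large $k$ we have $s=[X_s\cap[0,k)]-[C\cap[0,k)]$. So $s<t$, or $s+t=s'+t'$, holds if and only if the same relation holds between the values of all sufficiently long truncations. This is definable by Fact B. By (4) and Lemma 6.1, the order $\prec_\rho$ is determined by the parity of the first difference of the two sets and by which set contains it. ∎

**Lemma 6.3.** $\mathcal M_\rho$ interprets $\mathcal W_C$ in such a way that the map $s\mapsto X_s$ is definable.

*Proof.* Consider pairs $(s,t)$ with $s\le t$, identified when they have the same difference $t-s$. They form an interpreted copy $D$ of $(\mathbb N,+,<)$, which acts definably on $\mathbb Z$ by translation.

Let $U$ be the disjoint union of $D$ and $\mathbb Z$. For $d\in D$, let $X_d\in\Omega\cap\mathrm{Fin}$ satisfy $[X_d]=d$. For $u\in U$ write $v(u)=v(X_u)$. By Lemma 6.1, $v$ maps $U$ injectively into $(-\theta,1-\theta)$. Also $v(u+d)\equiv v(u)+d\theta\pmod1$ for $d\in D$.

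*The order $v(u)<v(u')$ on $U$ is definable.* On $\mathbb Z$ it is $\prec_\rho$. For $d\in D$ we have $v(d)+\theta=\{(d+1)\theta\}$. For distinct $x,y\in(0,1)$, we have $y<x$ if and only if $\{x-y\}<x$. So, by (4),
$$v(d)<v(s)\iff s-d-1\prec_\rho s\qquad(d\in D,\ s\in\mathbb Z).$$
For $d,d'\in D$, Fact C shows that $v(d)<v(d')$ if and only if $v(d)<v(s)<v(d')$ for some $s\in\mathbb Z$.

*The set $\{q_k:k\in\mathbb N\}\subseteq D$ is definable.* Call $d\in D$ a *record* if $v(d)$ is larger than all $v(d')$ with $d'<d$, or smaller than all of them. In particular $0$ is a record.

Suppose that $q_k\le d<q_{k+1}$ and that $v(d)$ is larger than all earlier values. Compare $X_d$ with the set of even numbers below $k$. By Lemma 6.1 they cannot differ below $k$, and $k$ must be even. So $X_d=\{k,k-2,\dots,0\}$. In the same way, a record minimum has $k$ odd and $X_d=\{k,k-2,\dots,1\}$.

Conversely, these sets give records, by the signs of the $\beta_i$. Since $q_k+q_{k-2}+\cdots=q_{k+1}-1$, the records are exactly the numbers $q_k-1$ for $k\ge0$.

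We represent the position $k\in\mathbb N$ by $q_k\in D$. Its parity is definable, since $k$ is even if and only if $v(q_k)>v(0)$, where $0\in D$.

*The relation $k\in X_u$ is definable.* Fix $k$ and $u\in U$, and let $m=[X_u\cap[0,k)]\in D$. We claim:

> Start at $v(u+q_k)$ on the circle $\mathbb R/\mathbb Z$ and move in the direction $(-1)^{k+1}$. The first point $v(m')$ encountered, with $m'\in D$ and $m'<q_k$, is $v(m)$.

For $m'<q_k$, let $I_{m'}\subseteq[-\theta,1-\theta]$ be the convex hull of
$$\{v(X):X\in\Omega,\ X\cap[0,k)=X_{m'}\}.$$
By Lemma 6.1, the interior of each of these intervals misses all the others. Put $e_{m'}=v(m')-\beta_k$. If $X\in\Omega$ and $X\cap[0,k)=X_{m'}$, then
$$v(X)-e_{m'}=(-\alpha)^k\big(v(X')+\theta\big),\qquad\text{where }X'=\{t\in\mathbb N:t+k\in X\}.$$
This vanishes for $X=X_{m'}\cup\{k+1,k+3,\dots\}$. So $e_{m'}$ is an endpoint of $I_{m'}$, and $I_{m'}$ extends from it in the direction $(-1)^k$.

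The open segment from $e_m$ to $v(u)$ lies in the interior of $I_m$, so it contains no $e_{m'}$, even modulo 1. Also $v(u)\not\equiv e_{m'}\pmod 1$, because $u+q_k\ne m'$. Rotating by $\beta_k$ proves the claim.

The claim defines $m$ from $u$ and $q_k$, using only the order on $U$ defined above. Finally, $k\in X_u$ if and only if $[X_u\cap[0,k+1)]\ge q_k$.

*The interpretation.* Every finite set has the form $X_d\cup X_{d'}$ with $d,d'\in D$. Every member of $S_C$ has the form $X_s\triangle(X_d\cup X_{d'})$ with $s\in\mathbb Z$. Membership in the sets so coded is definable, and hence so is their equality. ∎

**Proof of Theorem 1.** By Proposition 3.2 and Lemma 6.2, all $\mathcal M_{\rho(C)}$ with $C$ admissible have the same decidable theory $T$.

Let $C$ be admissible and satisfy $(D_A)$, and put $\rho=\rho(C)$. Suppose that $\mathrm{Th}(\mathcal M_\rho,R)\le_TA$. Let $\hat R\subseteq S_C^r$ be the image of $R$ under $s\mapsto X_s$. By Lemma 6.3, $\mathrm{Th}(\mathcal W_C,\hat R)\le_TA$. By Corollary 5.4, $\hat R$ is definable in $\mathcal W_C$. By Lemma 6.3 again, $R$ is definable in $\mathcal M_\rho$.

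Proposition 4.1 supplies continuum many such $C$, and $C\mapsto\rho(C)$ is injective by Lemma 6.1. The order $\prec_\rho$ determines $\rho$, since for $d\ne0$ we have $-d\prec_\rho0$ if and only if $\{d\theta\}\le\rho$. An isomorphism between two of our structures preserves $<$, so it is a translation. Each isomorphism class therefore contains only countably many of them. ∎

**Remark 6.4.** In Theorem 1, the order $\prec_\rho$ may be replaced by the Sturmian set
$$P=\{s\in\mathbb Z:\{s\theta+\rho\}<\theta\}.$$
Indeed, $s\in P$ if and only if $s\prec_\rho s-1$.

For the converse, put $P_0=\{s\in P:s-2\in P\}$ and $P_1=P\setminus P_0$. These correspond to the adjacent arcs $[0,3\theta-1)$ and $[3\theta-1,\theta)$. Write $s\to t$ if some translate of $(s,t)$ lies in $P_0\times P_1$. By Fact C, this means that $0<\{(t-s)\theta\}<\theta$. Such a step passes the point $0$ of the circle exactly when $s\notin P$ and $t\in P$. Since $3\theta>1$, Fact C shows that $s\prec_\rho t$ if and only if $t$ is reached from $s$ by one, two or three steps, none of which passes $0$.

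## 7. A computable example

**Proof of Theorem 2.** We construct an admissible $C$ satisfying $(D_\emptyset)$ whose gap lengths have computable nondecreasing approximations. We then use these approximations to present $\mathcal W_C$.

*Moves.* Let $(c,c')$ be a test pair in block $n$ of an admissible set. A *move* replaces it by a pair $(\tilde c,\tilde c')$ in the same residue class modulo $N_n$, with $\tilde c\ge c$ and $\tilde c'-\tilde c\ge c'-c$. All earlier points stay fixed. The later points are chosen successively, as small as possible, so that the set remains admissible and no gap becomes shorter. This is possible because the first gap of each block has a fixed length, while every other gap is subject only to a congruence and a lower bound.

*Construction.* Effectively list all pairs $(\psi_k,\chi_k)_{k\ge1}$ of partial computable $\{0,1\}$-valued functions, with $\psi_k$ defined on numbers and $\chi_k$ on sentences. Start with any computable admissible set.

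At stage $s$, a test pair in a block with label $k$ *wants different values* if $\chi_k(\sigma_k)$ has halted with output $0$ within $s$ steps. Otherwise it *wants equal values*. The pair is *content* if $\psi_k$ has halted on both its members within $s$ steps, with values as wanted.

At stage $s$, find the first test pair that is not content but can be made content by a move with $\tilde c'\le s$. If there is one, perform such a move.

*Verification.* Each pair changes what it wants at most once. After that has settled and all earlier pairs have stopped moving, it moves at most once more. By induction, every point eventually stops moving. The limit $C$ is therefore admissible.

Suppose that $\psi_k$ is the characteristic function of a set $B$ that is not u.p., and that $\chi_k$ is total. The existence arguments in the proof of Proposition 4.1 give the following.

- If $\chi_k(\sigma_k)=1$, every test pair in a block with label $k$ is eventually content. So $B$ splits none of them, and $\sigma_k$ is false in $(\mathcal W_C,B)$.
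- If $\chi_k(\sigma_k)=0$, at least one pair in every block with label $k$ is eventually content. So $\sigma_k$ is true in $(\mathcal W_C,B)$.

In neither case does $\chi_k$ decide $\mathrm{Th}(\mathcal W_C,B)$. If $B$ is not computable, that theory is undecidable anyway. So $(D_\emptyset)$ holds, and $\mathcal W_C$ is maximal decidable by Corollary 5.4.

*Presentation.* Let $g_j$ be the length of the $j$th gap of $C$, for $j\ge 0$. It is the limit of a nondecreasing sequence that is computable uniformly in $j$. So
$$J=\{(j,t)\in\mathbb N^2:t<g_j\}$$
is computably enumerable. With the lexicographic order and the subset $\{(j,0):j\in\mathbb N\}$, it is isomorphic to $(\mathbb N,<,C)$. A computable enumeration of $J$ without repetitions thus gives a computable copy of $(\mathbb N,<,C)$.

In this copy, represent the members of $\mathrm{Fin}$ by canonical codes of finite sets. Represent $C\triangle F\in S_C$ by a second copy of the code of $F$. The sorts, the order and membership are then computable. ∎

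Our examples depend on having elements that are not definable. We do not know whether there is a maximal decidable structure in which every element is definable.
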